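\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}

\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\diff}{\operatorname{diff}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\low}{\operatorname{low}}
\newcommand{\pa}{\operatorname{par}}
\newcommand{\Halve}{\textsc{Halve}}
\newcommand{\Extend}{\textsc{Extend}}

\title{On Online Minimum-Cost Matching\\with Polylogarithmic Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

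\begin{document}

\maketitle

\begin{abstract}
We study online minimum-cost bipartite matching with recourse. The servers are known in advance, $n$ clients arrive one at a time, every client must be matched at all times, and earlier clients may be reassigned.

For every metric space, we give a deterministic $(1+\eps)$-competitive algorithm that makes $O(\eps^{-1}\log(2/\eps)\log^6 n)$ reassignments per client, amortized. To our knowledge, the best ratios previously achieved with polylogarithmic recourse were $O(\log n)$ for general metrics and $3$ for the line~\cite{GKS20}.

We obtain the same ratio in arbitrary bipartite graphs with costs in $\{0\}\cup[1,W]$, using $O(\eps^{-1}\log(nW)\log^6 n)$ amortized recourse, and we show that the factor $\eps^{-1}\log W$ is necessary there. Both algorithms carry over to matchings the technique by which~\cite{GK25} keep errors from building up in incremental shortest paths.
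\end{abstract}

\section{Introduction}
Assigning clients to servers at minimum total cost is a basic problem of combinatorial optimization. In its \emph{online} version, the servers are given at the start and the clients arrive one by one. Each client must receive a server of its own on arrival. An algorithm is \emph{$\gamma$-competitive} if, after every arrival, its matching costs at most $\gamma$ times as much as the cheapest matching of the clients seen so far.

If assignments are irrevocable, no constant ratio is possible, even when the costs are distances in a metric space. For $n$ clients, the optimal deterministic ratio is $2n-1$~\cite{KP93,KMV94}. Randomized algorithms have ratio $\Omega(\log n)$ in general~\cite{MNP06} and $\Omega(\sqrt{\log n})$ already on the line~\cite{PS21}. Without the triangle inequality, an early decision may even leave a later client with no usable server.

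It is therefore natural to let the algorithm move clients that are already matched. The number of such reassignments is its \emph{recourse}, and the recourse divided by $n$ is its \emph{amortized recourse}. Recomputing an optimal matching after each arrival gives ratio $1$ with amortized recourse $O(n)$. The goal is to stay close to the optimum while moving only polylogarithmically many clients per arrival.

\subsection{Online matching with recourse}

\paragraph{Matching without costs.}
Suppose each client can use only some of the servers, and we just want to keep everybody matched. Grove, Kao, Krishnan and Vitter~\cite{GKKV95} introduced this problem and showed that amortized recourse $\Omega(\log n)$ is necessary. Bosek, Leniowski, Sankowski and Zych~\cite{BLSZ14} achieved $O(\sqrt n)$. Bernstein, Holm and Rotenberg~\cite{BHR19} then proved that always using a shortest augmenting path gives $O(\log^2 n)$. Their bound was extended to matroid constraints in~\cite{BGHKS24}. These results give no guarantee on the cost of the matching.

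\paragraph{Metric costs.}
Gupta, Krishnaswamy and Sandeep~\cite{GKS20} gave a deterministic $O(\log n)$-competitive algorithm with $O(\log n)$ amortized recourse for general metrics. For the line, they obtained ratio $3$ with the same recourse. Independently, Megow and N\"olke~\cite{MN20} obtained a constant ratio with $O(\log n)$ amortized recourse on the line. They also achieved ratio $1+\eps$ for \emph{alternating} instances on the line, in which at most one client lies between any two consecutive servers. Matuschke, Schmidt-Kraepelin and Verschae~\cite{MSV19} studied a two-stage version of metric perfect matching.

These works leave open whether polylogarithmic recourse suffices for a \emph{constant} ratio in general metrics. As far as we know, ratio $1+\eps$ with polylogarithmic recourse has been open even on the line. For online spanning trees, by contrast, ratio $1+\eps$ is achievable with amortized recourse depending only on $\eps$~\cite{MSVW16}.

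\paragraph{General costs.}
For non-metric costs, the low-recourse methods we know of relax the problem. They allow servers to be overloaded~\cite{GKS14,BBLS23}, or they maximize weight and may leave clients unmatched~\cite{SS21}. Either relaxation makes long augmenting paths avoidable, and such paths are the main difficulty of our problem.

\subsection{Our contribution}
We show that polylogarithmic recourse is enough to stay within $1+\eps$ of the optimum, with every client matched and no server overloaded. All our algorithms are deterministic, run in polynomial time, and do not need to know $n$.\footnote{We assume $n\geq 2$ in asymptotic bounds. Since $n$ is unknown to the algorithms, the bounds hold for every prefix of the input.} Let $\OPT_t$ be the minimum cost of matching the first $t$ clients. Our main tool gives an additive guarantee when a bound on the optimum is known.

\begin{theorem}\label{t:additive}
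Let $\eps\in(0,1)$ and $B>0$ be given. Suppose $n$ clients arrive with arbitrary non-negative costs and $\OPT_n\leq B$. There is an online algorithm whose matching after $t$ arrivals costs at most $\OPT_t+\eps B$ for every $t$, and whose total recourse is $O(\eps^{-1}n\log^6 n)$.
\end{theorem}

From it we derive an answer to the questions above.

\begin{theorem}\label{t:metric}
Let $\eps\in(0,1)$. In every metric space, online minimum-cost matching has a $(1+\eps)$-competitive algorithm with amortized recourse $O(\eps^{-1}\log(2/\eps)\log^6 n)$.
\end{theorem}

This bound does not depend on the aspect ratio of the metric or on the number of servers. Without the triangle inequality, the range of the costs enters logarithmically.

\begin{theorem}\label{t:general}
Let $\eps\in(0,1)$. In bipartite graphs with edge costs in $\{0\}\cup[1,W]$, online minimum-cost matching has a $(1+\eps)$-competitive algorithm with amortized recourse $O(\eps^{-1}\log(nW)\log^6 n)$.

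For $W\geq 3$ and $n\geq 4$, every $(1+\eps)$-competitive algorithm has amortized recourse $\Omega(\min\{n,\eps^{-1}\log W\})$ on some such instance.
\end{theorem}

Hence the first part of Theorem~\ref{t:general} is optimal up to a polylogarithmic factor in $n$. We have not tried to minimize the exponent $6$. Our results do not decide whether a constant ratio is possible in metrics with \emph{constant} amortized recourse.

\paragraph{Techniques.}
Our starting point is the work of G\'orkiewicz and Karczmarz~\cite{GK25} on incremental shortest paths, which builds on~\cite{CZ21,KMP22}. They face the following tension. Tolerating a small slack makes updates cheap, but the slacks add up. Their solution has two parts.
\begin{itemize}
\item Lazy steps are redone in batches of geometrically growing size. Every stored value has a logarithmic \emph{rank}, and its error is one slack per unit of rank.
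\item The work is charged to a monotone quantity. In their offline algorithm, a vertex is costly for a time interval only if its distance estimate moves by more than the slack there. This can happen in only a few of the disjoint intervals on one level of the recursion.
\end{itemize}
We follow both parts, with recourse in place of running time. The matching for time $t$ is derived from an earlier matching by adding one batch of clients, and its rank is the number of such derivations behind it. Each derivation may waste $\eps B/\log n$, roughly.

What has to be found is the monotone quantity. The optimum itself does not work: when all costs are zero it never moves, and yet long augmenting paths may be forced. We instead use the values of $O(\log^2 n)$ linear programs in which the servers have slightly reduced capacity and clients may be rejected for a penalty. We prove that if one of these values barely moves during a batch, then half of the waiting clients can be added along augmenting paths that are both short and cheap. The paths are short because of the spare capacity, and cheap because their new edges are tight for an optimal dual solution. Importantly, this holds for \emph{any} current matching of cost $O(B)$, whether or not it is related to that dual solution.

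Two further ingredients come from earlier work. That spare capacity forces short augmenting paths, and that long paths can be counted one length scale at a time, is the heart of~\cite{BHR19}; see also~\cite{GKS14}. Our schedule of batches is the logarithmic method~\cite{BS80}, which~\cite{GKS20} already applied to metric matching. There, each of the $O(\log n)$ batches may cost a constant multiple of the optimum, which is the source of their ratio.

\subsection{Further related work}
Recourse has also been studied for online Steiner trees~\cite{GGK16}, for scheduling and flows~\cite{GKS14}, and for general packing and covering constraints~\cite{BBLS23}. Our results extend to servers with integer capacities, by making copies of each server.

\subsection{Organization}
Section~\ref{sec:prelims} fixes the notation. Section~\ref{sec:halve} describes the procedure that matches half of the waiting clients, and Section~\ref{sec:additive} uses it to prove Theorem~\ref{t:additive}. Sections~\ref{sec:general} and~\ref{sec:metric} prove Theorems~\ref{t:general} and~\ref{t:metric}, respectively.

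\section{Preliminaries}\label{sec:prelims}
Let $S$ be the finite set of servers. Clients are numbered $1,2,\ldots$ in order of arrival. We write $[t]=\{1,\ldots,t\}$ and $(a,t]=[t]\setminus[a]$. On arrival, a client $i$ reveals its edges $ij$, where $j\in S$, and their costs $c(i,j)\geq 0$. We assume that the clients seen so far can always be matched. In the \emph{metric} case, all client-server pairs are edges and $c$ is the distance function of a metric space containing the clients and servers.

The cost $c(M)$ of a matching $M$ is the total cost of its edges. Note that $\OPT_t$ is non-decreasing in $t$. For matchings $M$ and $N$, let $\diff(M,N)$ be the number of clients that have different servers in the two, or are matched in only one of them. This function satisfies the triangle inequality. An algorithm that outputs $M_1,M_2,\ldots$ has total recourse at most $\sum_t\diff(M_{t-1},M_t)$, where $M_0=\emptyset$.

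An \emph{$M$-augmenting path} is a simple path $i_0,j_0,i_1,j_1,\ldots,i_r,j_r$ such that the client $i_0$ and the server $j_r$ are unmatched in $M$, and $i_{s+1}j_s\in M$ for all $s<r$. \emph{Augmenting} along it gives server $j_s$ to client $i_s$ for all $s\leq r$. We use the following standard fact about the symmetric difference $M\oplus N$.

\begin{observation}\label{o:paths}
Suppose every client matched in $M$ is matched in $N$. Then the clients matched in $N$ but not in $M$ are the starting points of vertex-disjoint $M$-augmenting paths in $M\oplus N$.
\end{observation}
\begin{proof}
The component of such a client in $M\oplus N$ is an alternating path starting with an edge of $N$. Any client it enters by an edge of $M$ has a different edge in $N$, so the path continues. Hence it ends at a server, which is unmatched in $M$. Each path has just one end at a client, so different clients give different components.
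\end{proof}

\section{Halving the set of unmatched clients}\label{sec:halve}
In this section we define and analyze the procedure $\Halve$, which is the only place where our algorithm uses augmenting paths. Let $n$ be a power of two that bounds the number of clients, and put $L:=\log_2 n+1$. Let $B>0$, and let $\tau\in(0,1]$ be an accuracy parameter.

A \emph{scale} is a pair $(q,h)$ of powers of two with $1\leq q\leq n$ and $2q\leq h\leq 2n$. Roughly, $q$ is the number of waiting clients and $h$ is the recourse we are prepared to spend on them. For a given scale, put
\[ \sigma:=q/h,\qquad \pi:=32B/q,\qquad \theta:=\tau B/q. \]
Note that $\sigma\leq 1/2$ and $\theta\leq\pi/2$.

\paragraph{A relaxation with spare capacity.}
Let $A$ be a set of clients with penalties $\pi_i\geq 0$. Consider the following linear program, which has a variable $x_{ij}\geq 0$ for each edge of a client in $A$ and a variable $z_i\geq 0$ for each $i\in A$:
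\begin{equation}\label{eq:lp}
\begin{aligned}
\text{minimize}\quad &\sum_{ij}c(i,j)\,x_{ij}+\sum_{i\in A}\pi_iz_i\\
\text{subject to}\quad &\sum_j x_{ij}+z_i=1 &&\text{for all } i\in A,\\
&\sum_i x_{ij}\leq 1-\sigma &&\text{for all } j\in S.
\end{aligned}
\end{equation}
Here $z_i$ is the rejected fraction of client $i$. The program is feasible and bounded. Let $(x,z)$ be an optimal solution. By linear programming duality and complementary slackness, there are reals $u_i$ for $i\in A$ and $p_j\geq 0$ for $j\in S$ such that
\begin{align}
u_i&\leq c(i,j)+p_j &&\text{for every edge $ij$, with equality if $x_{ij}>0$,}\label{eq:edge}\\
u_i&\leq \pi_i &&\text{for every $i\in A$, with equality if $z_i>0$.}\label{eq:client}
\end{align}
We call an edge \emph{tight} if~\eqref{eq:edge} holds for it with equality.

Let $F_{q,h}(A)$ be the optimal value of~\eqref{eq:lp} when all penalties equal $\pi$. These values are the monotone quantities to which we will charge the recourse.

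\begin{observation}\label{o:potential}
If $A\subseteq A'$, then $0\leq F_{q,h}(A)\leq F_{q,h}(A')$. If $\OPT_t\leq B$, then $F_{q,h}([t])\leq 34Bn/h$.
\end{observation}
\begin{proof}
Restricting a solution to $A$ keeps it feasible and does not increase its cost. For the second claim, put $x_{ij}=1-\sigma$ on the edges of an optimal matching of $[t]$, and $z_i=\sigma$ for all $i$. This costs at most $B+\pi\sigma n=B+32Bn/h$, and $B\leq 2Bn/h$.
\end{proof}

\paragraph{The procedure.}
The input of $\Halve$ (Algorithm~\ref{alg:halve}) is a matching $M$, a set $U$ of clients unmatched in $M$, and a scale. Let $C$ be the set of clients matched in $M$. The procedure solves~\eqref{eq:lp} with the high penalty $\pi$ on $C$ and the low penalty $\theta$ on $U$. It then augments along tight edges.

A client of $C$ that the program is willing to reject gets a private \emph{dummy} server, at which a search may stop. Paths that end at a dummy server are thrown away at the end. We will see that there are few of them, because each contains expensive edges of $M$.

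\begin{algorithm}[t]
\caption{$\Halve(M,U,q,h)$}\label{alg:halve}
\begin{algorithmic}[1]
\State Solve~\eqref{eq:lp} for $A=C\cup U$, with penalty $\pi$ on $C$ and $\theta$ on $U$, obtaining $x,z,u,p$
\State Let $H$ be the set of tight edges
\For{$i\in C$ with $u_i=\pi$}
  \State Create a dummy server adjacent only to $i$, and add its edge to $H$
\EndFor
\State $N:=M$
\While{more than $|U|/4$ clients of $U$ are unmatched in $N$}
  \State Find a shortest $N$-augmenting path from $U$ whose edges outside $N$ all lie in $H$\label{line:path}
  \State Augment $N$ along this path
\EndWhile
\State Let $\mathcal{P}$ be the set of $M$-augmenting paths in $M\oplus N$ given by Observation~\ref{o:paths}
\State \Return $M$ augmented along those paths of $\mathcal{P}$ that do not end at a dummy server
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{l:halve}
Suppose that $c(M)\leq 2B$, that $q/2<|U|\leq q$, and that
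\begin{equation}\label{eq:quiet}
F_{q,h}(C\cup U)-F_{q,h}(C)\leq \tau B/16.
\end{equation}
Then $\Halve(M,U,q,h)$ returns a matching $M'$ that matches all of $C$, at least half of $U$, and no other clients. Moreover, $c(M')\leq c(M)+\tau B$ and $\diff(M,M')\leq 2hL$.
\end{lemma}

We split the proof into three steps, all under the assumptions of Lemma~\ref{l:halve}. Let $D:=\sum_{i\in U}z_i$ be the total rejected amount of $U$.

\begin{lemma}\label{l:rejected}
We have $D<|U|/8$.
\end{lemma}
\begin{proof}
Let $V$ be the optimal value of the program solved by $\Halve$. Since $\theta\leq\pi$, we have $V\leq F_{q,h}(C\cup U)$. The restriction of $(x,z)$ to $C$ is feasible for the program defining $F_{q,h}(C)$, and it costs at most $V-\theta D$. Hence, by~\eqref{eq:quiet},
\[ \theta D\leq V-F_{q,h}(C)\leq \tau B/16. \]
This gives $D\leq q/16<|U|/8$.
\end{proof}

\begin{lemma}\label{l:short}
The path sought in line~\ref{line:path} always exists, and it contains at most $1+\ln(2n)/\sigma$ clients.
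\end{lemma}
\begin{proof}
Let $A_0$ be the set of clients of $U$ that are unmatched in $N$. Given $A_r$, let $Y_r$ be the set of servers joined to $A_r$ by an edge of $H$. If $Y_r$ contains a server unmatched in $N$, we stop. Otherwise, let $A_{r+1}$ consist of $A_0$ and the clients matched in $N$ to the servers of $Y_r$. This is a breadth-first search, and $A_0\subseteq A_1\subseteq\cdots$. If it stops at step $r$, we obtain a suitable augmenting path with at most $r+1$ clients.

Suppose the search does not stop at step $r$. We first show that no client of $A_r$ has a dummy server. Assume that $i\in A_r$ has one, and let $s\leq r$ be minimal with $i\in A_s$. Since $i\in C$, we have $s\geq 1$, so the server of $i$ in $N$ belongs to $Y_{s-1}$. The dummy server of $i$ does not belong to $Y_{s-1}$, as its only neighbor is $i$. Thus the dummy server is unmatched in $N$ and lies in $Y_s$. The search would then have stopped at step $s$, a contradiction.

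Consequently, every $i\in A_r\cap C$ has $u_i<\pi$, and so $z_i=0$ by~\eqref{eq:client}. It follows that $\sum_{i\in A_r}\sum_jx_{ij}\geq |A_r|-D$. By~\eqref{eq:edge}, all this mass lies on tight edges, so it goes to servers of $Y_r$. Each of them receives at most $1-\sigma$. Since $|A_{r+1}|=|A_0|+|Y_r|$, we obtain
\[ |A_{r+1}|-D\geq (|A_0|-D)+\frac{|A_r|-D}{1-\sigma}. \]
By the loop condition and Lemma~\ref{l:rejected}, $|A_0|>|U|/4>2D$. Therefore $|A_0|-D\geq|A_0|/2\geq 1/2$. By induction, whenever $A_r$ is defined,
\[ n\geq |A_r|-D\geq \tfrac12(1-\sigma)^{-r}\geq \tfrac12e^{\sigma r}. \]
Hence the search stops at some step $r\leq\ln(2n)/\sigma$.
\end{proof}

\begin{lemma}\label{l:cheap}
Let $P\in\mathcal{P}$. If $P$ does not end at a dummy server, then augmenting $M$ along $P$ increases its cost by at most $\theta$. Otherwise, the edges of $M$ on $P$ have total cost at least $\pi/2$.
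\end{lemma}
\begin{proof}
Write $P=i_0,j_0,\ldots,i_r,j_r$. Its edges $i_sj_s$ lie in $N\setminus M$, and hence in $H$. For $s<r$, the server $j_s$ is matched in $M$, so it is not a dummy and the edge $i_sj_s$ is tight. Applying~\eqref{eq:edge} to $i_sj_s$ and to $i_{s+1}j_s$ gives
\[ c(i_s,j_s)-c(i_{s+1},j_s)\leq (u_{i_s}-p_{j_s})-(u_{i_{s+1}}-p_{j_s})=u_{i_s}-u_{i_{s+1}}. \]
Note that this does not require the edge $i_{s+1}j_s$ of $M$ to be tight. Since $i_0\in U$, we have $u_{i_0}\leq\theta$ by~\eqref{eq:client}. Summing over $s<r$ yields
\begin{equation}\label{eq:telescope}
\sum_{s<r}c(i_s,j_s)-\sum_{s<r}c(i_{s+1},j_s)\leq\theta-u_{i_r}.
\end{equation}
If $j_r$ is not a dummy, then $c(i_r,j_r)=u_{i_r}-p_{j_r}\leq u_{i_r}$. Adding this to~\eqref{eq:telescope} proves the first claim. If $j_r$ is a dummy, then $u_{i_r}=\pi$. As costs are non-negative, \eqref{eq:telescope} gives $\sum_{s<r}c(i_{s+1},j_s)\geq\pi-\theta\geq\pi/2$.
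\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:halve}]
When the loop ends, $N$ matches all of $C$ and at least $3|U|/4$ clients of $U$. Thus $|\mathcal{P}|\geq 3|U|/4$. The paths of $\mathcal{P}$ are disjoint, so by Lemma~\ref{l:cheap}, the number of them ending at a dummy server is at most
\[ \frac{c(M)}{\pi/2}\leq\frac{q}{8}<\frac{|U|}{4}. \]
Hence $M'$ matches at least half of $U$. Again by Lemma~\ref{l:cheap}, $c(M')\leq c(M)+|U|\theta\leq c(M)+\tau B$.

Finally, $M'\oplus M\subseteq N\oplus M$, and $N$ arises from $M$ by at most $q$ augmentations. By Lemma~\ref{l:short},
\[ \diff(M,M')\leq\diff(M,N)\leq q+\frac{q\ln(2n)}{\sigma}=q+h\ln(2n)\leq 2hL. \qedhere \]
\end{proof}

\section{An algorithm for a known bound on the optimum}\label{sec:additive}
We now prove Theorem~\ref{t:additive}. Calling $\Halve$ once per arrival would not do, as each call may add $\tau B$ to the error. Following~\cite{GK25}, we make sure that the current matching depends on only polylogarithmically many calls.

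\subsection{Basic setup}
Assume for now that we know a power of two $n$ that bounds the number of clients. We remove this assumption at the end of the section. As before, $L=\log_2n+1$, and we set $\tau:=\eps/L^2$.

For $t\geq 1$, let $\low(t)$ be the largest power of two dividing $t$, and let $\pa(t):=t-\low(t)$. The \emph{batch} of $t$ is the set $(\pa(t),t]$, and its \emph{level} is $\log_2\low(t)$. There are at most $L$ levels, and the batches on one level are pairwise disjoint. Let $\rank(t)$ be the number of ones in the binary representation of $t$. Then $\rank(t)=\rank(\pa(t))+1\leq L$.

For every time $t$, the algorithm computes and stores a matching $M_t$ of $[t]$, starting from $M_0=\emptyset$. It maintains the following.

\begin{invariant}\label{inv}
For every $t$, we have $c(M_t)\leq\OPT_t+\rank(t)\cdot L\tau B$.
\end{invariant}

Since $\rank(t)\cdot L\tau\leq\eps$, this implies the cost bound of Theorem~\ref{t:additive}.

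\subsection{Handling arrivals}
When client $t$ arrives, we output $M_t:=\Extend(t)$, see Algorithm~\ref{alg:extend}. The procedure ignores $M_{t-1}$ unless $\pa(t)=t-1$. It goes back to $M_{\pa(t)}$ and adds the whole batch of $t$ by repeated halving. In each round it uses the smallest $h$ for which the following test guarantees success.

\begin{definition}[quiet batches]
A batch $(a,t]$ is \emph{quiet} at scale $(q,h)$ if
\[ F_{q,h}([t])-F_{q,h}([a])\leq\tau B/16. \]
Otherwise, it is \emph{loud} at that scale.
\end{definition}

\begin{algorithm}[t]
\caption{$\Extend(t)$}\label{alg:extend}
\begin{algorithmic}[1]
\State $M:=M_{\pa(t)}$
\While{the set $U$ of clients of $[t]$ unmatched in $M$ is non-empty}
  \State Let $q$ be the smallest power of two with $q\geq|U|$
  \If{the batch of $t$ is loud at scale $(q,h)$ for all $h\in\{2q,4q,\ldots,2n\}$}
    \State \Return a minimum-cost matching of $[t]$\label{line:reset}
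  \EndIf
  \State Let $h$ be minimal such that the batch of $t$ is quiet at scale $(q,h)$
  \State $M:=\Halve(M,U,q,h)$
\EndWhile
\State \Return $M$
\end{algorithmic}
\end{algorithm}

\subsection{Error analysis}

\begin{lemma}\label{l:error}
Every call to $\Halve$ satisfies the assumptions of Lemma~\ref{l:halve}. Within one call to $\Extend$, the value of $q$ at least halves from each round to the next. Moreover, Invariant~\ref{inv} holds.
\end{lemma}
\begin{proof}
We use induction on $t$, and for fixed $t$ on the number of rounds. Let $a=\pa(t)$. Suppose the claims hold for earlier times, and that $r$ rounds of $\Extend(t)$ have been completed as in Lemma~\ref{l:halve}. Each of them left at most $|U|/2\leq q/2$ clients unmatched, so $q$ at least halved each time. The first value of $q$ is $\low(t)\leq n$, and hence $r\leq L$. The current matching $M$ therefore satisfies
\begin{equation}\label{eq:error}
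c(M)\leq c(M_a)+r\tau B\leq\OPT_a+(\rank(a)+1)L\tau B\leq\OPT_t+\rank(t)\cdot L\tau B.
\end{equation}
In particular, $c(M)\leq B+\eps B\leq 2B$.

Suppose $\Halve$ is called next. We have $q/2<|U|\leq q$ by the choice of $q$. The set $C$ of matched clients contains $[a]$, and $C\cup U=[t]$. By Observation~\ref{o:potential} and the choice of $h$,
\[ F_{q,h}(C\cup U)-F_{q,h}(C)\leq F_{q,h}([t])-F_{q,h}([a])\leq\tau B/16. \]
So all assumptions of Lemma~\ref{l:halve} hold for this call as well.

If instead the procedure returns, it returns either $M$ or an optimal matching. Invariant~\ref{inv} follows from~\eqref{eq:error} in the first case and is trivial in the second.
\end{proof}

\subsection{Recourse analysis}
We first observe that it is enough to compare each matching with the one it was derived from.

\begin{observation}\label{o:tour}
We have $\sum_t\diff(M_{t-1},M_t)\leq 2\sum_t\diff(M_{\pa(t)},M_t)$.
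\end{observation}
\begin{proof}
Consider the tree on the times $0,1,2,\ldots$ in which $\pa(t)$ is the parent of $t$. Give the edge between them the length $\diff(M_{\pa(t)},M_t)$. By the triangle inequality, $\diff(M_{t-1},M_t)$ is at most the tree distance between $t-1$ and $t$. The subtree of a time $t\geq 1$ consists of consecutive times, namely those from $t$ to $t+\low(t)-1$. Hence a walk that visits the times in increasing order along tree paths uses each edge at most twice.
\end{proof}

The next lemma is the counterpart of the per-level bound on costly recursive calls in~\cite{GK25}.

\begin{lemma}\label{l:loud}
On each level, at most $544n/(h\tau)$ batches are loud at a given scale $(q,h)$.
\end{lemma}
\begin{proof}
By Observation~\ref{o:potential}, $F_{q,h}([t])$ is non-decreasing in $t$ and stays between $0$ and $34Bn/h$. It grows by more than $\tau B/16$ over every loud batch, and the batches on one level are disjoint.
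\end{proof}

\begin{lemma}\label{l:recourse}
We have $\sum_t\diff(M_{\pa(t)},M_t)=O(nL^6/\eps)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:halve}, a call to $\Halve$ at scale $(q,h)$ contributes at most $2hL$ to the sum. A return in line~\ref{line:reset} of Algorithm~\ref{alg:extend} contributes at most $n$.

Consider first the calls with $h=2q$. Within $\Extend(t)$, the values of $q$ are distinct powers of two not exceeding $\low(t)$. These calls thus contribute at most $8L\cdot\low(t)$. This is at most $8nL$ per level, and at most $8nL^2$ in total.

Every other contribution is charged to a scale at which the batch is loud. A call with $h>2q$ is charged to $(q,h/2)$, where the batch is loud by the minimality of $h$. A return in line~\ref{line:reset} is charged to $(q,2n)$. In both cases, the amount charged to a scale $(q,h')$ is at most $4h'L$. By Lemma~\ref{l:error}, a batch is charged at most once for each $q$.

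By Lemma~\ref{l:loud}, the total charge for one level and one scale $(q,h')$ is at most
\[ \frac{544n}{h'\tau}\cdot 4h'L=O(nL/\tau). \]
There are at most $L$ levels and at most $L^2$ scales. The charges therefore sum to $O(nL^4/\tau)=O(nL^6/\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:additive}]
For known $n$, combine Lemma~\ref{l:error}, Observation~\ref{o:tour} and Lemma~\ref{l:recourse}. Otherwise, start with $n=1$. When client $n+1$ arrives, double $n$, feed all clients seen so far to a fresh copy of the algorithm, and switch to its matching. The switch reassigns at most $n$ clients. The bounds for the successive copies grow geometrically, so their sum is within a constant factor of the last one.

The algorithm only solves polynomially many linear programs and minimum-cost matching problems, and runs breadth-first searches. It therefore takes polynomial time.
\end{proof}

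\section{General costs}\label{sec:general}
In this section we prove Theorem~\ref{t:general}.

\paragraph{The upper bound.}
At time $t$, let $B$ be the smallest power of two with $B\geq\max\{1,\OPT_t\}$. We run the algorithm of Theorem~\ref{t:additive} with this $B$ and with accuracy $\eps/2$. Whenever $B$ changes, we feed all clients seen so far to a fres copy and switch to its matching.

If $\OPT_t\geq 1$, then $B<2\,\OPT_t$, so the cost is at most $\OPT_t+\eps B/2\leq(1+\eps)\OPT_t$. Otherwise $\OPT_t=0$ and $B=1$. The cost is then below $1$, and hence it is $0$.

Since $\OPT_n\leq nW$, the bound $B$ takes $O(\log(nW))$ values. Each of them accounts for $O(\eps^{-1}n\log^6n)$ reassignments, including at most $n$ for the switch. This proves the first part of the theorem.

\paragraph{The lower bound.}
Let $\ell:=\lfloor n/2\rfloor\geq 2$ and $K:=\min\{\ell,\lfloor\log_{1+2\eps}W\rfloor\}$. As $W\geq 3$, we have $K\geq 1$ and $K=\Omega(\min\{n,\eps^{-1}\log W\})$.

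The first $\ell$ clients are $a_1,\ldots,a_\ell$. For each $i<\ell$, a server $b_i$ has zero-cost edges to $a_i$ and $a_{i+1}$. There are also \emph{exit} servers $e_0,\ldots,e_K$. The exit $e_r$ has an edge of cost $(1+2\eps)^r\leq W$, which goes to $a_1$ if $r$ is even and to $a_\ell$ if $r$ is odd. Next, $K$ further clients arrive, and the $r$-th of them has a single edge, of cost zero, to $e_{r-1}$. Any remaining clients get private servers at cost zero.

Consider the moment when exactly $r\in\{0,\ldots,K\}$ of the further clients have arrived. They occupy $e_0,\ldots,e_{r-1}$. There are only $\ell-1$ servers $b_i$, so $a_1$ or $a_\ell$ must use an exit. The optimum is $(1+2\eps)^r$, attained with $e_r$. Every later exit alone costs more than $1+\eps$ times this amount. A $(1+\eps)$-competitive algorithm must therefore use $e_r$ and no later exit.

This determines the matching. For even $r$, each $a_i$ with $i>1$ uses $b_{i-1}$. For odd $r$, each $a_i$ with $i<\ell$ uses $b_i$. Thus each of the $K$ further arrivals reassigns all of $a_1,\ldots,a_\ell$, and the total recourse is at least $K\ell=\Omega(nK)$. \qed

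\section{Metric costs}\label{sec:metric}
It remains to prove Theorem~\ref{t:metric}. In a metric, we can remove the dependence on the range of the costs by fixing the servers of old clients once the optimum has grown enough. The next lemma shows that this does little harm. It is the usual alternating-path argument for online metric matching, cf.~\cite{KP93,KMV94,GKS20}.

\begin{lemma}\label{l:freeze}
Let $a\leq t$, and let $Z$ be a matching of $[a]$. The clients of $(a,t]$ can be matched to servers not used by $Z$ at total cost at most $\OPT_t+c(Z)$.
\end{lemma}
\begin{proof}
Let $N$ be an optimal matching of $[t]$. By Observation~\ref{o:paths}, $Z\oplus N$ contains disjoint paths from the clients of $(a,t]$ to servers not used by $Z$. Match the two ends of each path. By the triangle inequality, this costs at most $c(N)+c(Z)$.
\end{proof}

\subsection{The algorithm}
As long as $\OPT_t=0$, we match each new client to a free server at distance zero, without any recourse. Such a server exists by Lemma~\ref{l:freeze}. Let $Z_*$ be the matching built by the end of this initial period.

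For an integer $k$, let $t_k$ be the last time $t\in\{0,\ldots,n\}$ with $\OPT_t\leq 4^k$. \emph{Phase $k$} consists of the times in $(t_{k-1},t_k]$, and it may be empty. We define nested matchings $Z_k$ of $[t_k]$ as follows. If $\OPT_{t_k}=0$, which holds for all sufficiently small $k$, then $Z_k:=Z_*$. Otherwise, $Z_k$ is $Z_{k-1}$ together with a cheapest matching of $(t_{k-1},t_k]$ to the servers not used by $Z_{k-1}$. By Lemma~\ref{l:freeze}, $c(Z_k)\leq 2c(Z_{k-1})+4^k$. By induction,
\begin{equation}\label{eq:frozen}
c(Z_k)\leq 2\cdot 4^k.
\end{equation}

Let $g:=\lceil\log_4(32/\eps)\rceil$. When phase $k$ begins, the optimum exceeds $4^{k-1}$, so $t_{k-g}$ and $Z_{k-g}$ are already known. Throughout the phase, the clients of $[t_{k-g}]$ are matched according to $Z_{k-g}$. All later clients are called \emph{active}. We match them to the remaining servers using a fresh copy of the algorithm of Theorem~\ref{t:additive}, with $B:=2\cdot 4^k$ and accuracy $\eps/16$. The active clients that arrived before the phase are fed to this copy first.

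\subsection{Error analysis}
Let $t$ belong to phase $k$. By Lemma~\ref{l:freeze} and~\eqref{eq:frozen}, the active clients can be matched to the remaining servers at cost at most
\[ \OPT_t+c(Z_{k-g})\leq 4^k+2\cdot 4^{k-g}\leq B. \]
So Theorem~\ref{t:additive} applies. Including $Z_{k-g}$, our matching costs at most
\[ \OPT_t+2c(Z_{k-g})+\frac{\eps B}{16}\leq\OPT_t+\Bigl(16\cdot 4^{-g}+\frac{\eps}{2}\Bigr)4^{k-1}\leq(1+\eps)\OPT_t. \]
The last step uses $4^{-g}\leq\eps/32$ and $4^{k-1}<\OPT_t$.

\subsection{Recourse analysis}
Let $n_k:=t_k-t_{k-g}$ be the number of active clients at the end of phase $k$. A client that arrives in phase $k$ is active only in phases $k,\ldots,k+g-1$, and clients of the initial period are never active. Hence $\sum_kn_k\leq gn$.

By Theorem~\ref{t:additive}, the recourse within phase $k$ is $O(\eps^{-1}n_k\log^6n)$. Now consider the switch from a non-empty phase $k$ to the next non-empty phase $k'$. Since $Z_{k'-g}$ contains $Z_{k-g}$, the switch reassigns only clients that were active in phase $k$, and there are $n_k$ of them. The switch out of the initial period reassigns nobody, as every $Z_k$ contains $Z_*$.

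The total recourse is thus $O(\eps^{-1}gn\log^6n)$. Since $g=O(\log(2/\eps))$, this completes the proof of Theorem~\ref{t:metric}. \qed

\end{document}
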